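\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sub}{\operatorname{sub}}
\newcommand{\eps}{\epsilon}

\title{A Zero--One Law for Spectral Sums in Data Streams\\ via Mixed Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle
\begin{abstract}
We determine which spectral sums of sparse matrices can be approximated in one pass over a data stream, and with how much memory. Previous work treated Schatten norms and functions that resemble them. Our classification covers every function $f$, with no assumption of continuity, monotonicity or growth. It rests on mixed differences, which are alternating sums over the $2^t$ ways of switching $t$ disjoint parts of a matrix. For additive error $\eps n$ on $n\times n$ zero-one matrices with $O(1)$ ones per row and column, we prove the following.
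\begin{enumerate}
\item The sum $\sum_i f(\lambda_i)$ over the eigenvalues of a graph can be estimated to every accuracy in space $n^{1-c}$, for some fixed $c>0$, if and only if it equals the trace of a polynomial in the adjacency matrix. For degree $k\ge2$, the optimal space is $n^{1-1/\lfloor k/2\rfloor}$ up to a logarithmic factor.
\item For sums $\sum_i f(\sigma_i)$ over singular values, the tractable cases are exactly those given by even polynomials. This completes, for sparse matrices, the classification begun by Li and Woodruff in 2016.
\item For any graph parameter that is additive over components, the optimal space exponent is $1-1/\nu$, where $\nu$ is the largest matching number in its expansion into subgraph counts.
\end{enumerate}
The main step is algebraic. We show that a spectral sum whose mixed differences of some order all vanish is the trace of a polynomial. The proof uses graph lifts, block circulant matrices and cyclotomic polynomials.
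\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

This paper uses \emph{mixed differences} to decide which functions of a matrix spectrum a streaming algorithm can approximate. A mixed difference is an alternating sum of the values of a function on $2^t$ matrices, which differ only inside $t$ disjoint blocks. We show that one nonzero mixed difference forces a space lower bound, and that an efficient algorithm exists when they all vanish. We then determine when they all vanish for a function of the spectrum.

We state the three resulting classifications first. Section~\ref{sec:eig} concerns eigenvalues of graphs, Section~\ref{sec:sv} concerns singular values of matrices, and Section~\ref{sec:add} concerns general additive graph parameters. Section~\ref{sec:overview} explains the method. Full proofs are in the appendix.

\subsection{Only Polynomials Have Small-Space Spectral Sums}\label{sec:eig}

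A basic question about data streams, going back to Alon, Matias and Szegedy~\cite{ams99}, asks for which functions $f$ the sum $\sum_i f(x_i)$ over the coordinates of a vector can be approximated in small space. Braverman and Ostrovsky~\cite{bo10} proved a zero--one law for monotone $f$. Braverman, Chestnut, Woodruff and Yang~\cite{bcwy16} extended it to nearly all $f$. For matrices, eigenvalues take the place of coordinates.

\begin{definition}[Spectral sum]
Let $f:\R\to\R$ be any function. For a real symmetric matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_n$, let
\[
\Phi_f(A):=\sum_{i=1}^n f(\lambda_i).
\]
For a finite simple graph $G$, we write $\Phi_f(G)$ for the value on its adjacency matrix.
\end{definition}

Examples include the rank, the multiplicity of an eigenvalue, the number of eigenvalues in an interval, the graph energy ($f(x)=|x|$), the Estrada index ($f(x)=e^x$) and regularized log-determinants. In fact every graph parameter that depends only on the spectrum and is additive over components has this form (Fact~\ref{fact:all}).

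\begin{definition}[Estimation in a stream]\label{def:estimate}
An algorithm \emph{$(\Delta,\eps)$-estimates} a graph parameter $\psi$ if the following holds for every $n$-vertex graph $G$ of maximum degree at most $\Delta$. Given $n$ and one pass over the edges of $G$ in an arbitrary order, it outputs a number within $\eps n$ of $\psi(G)$ with probability at least $2/3$.
\end{definition}

We treat $\Delta$ and $\eps$ as constants, so the whole graph fits in $O(n\log n)$ bits. If $f$ is a polynomial, then $\Phi_f$ is a combination of closed-walk counts, and sampling does polynomially better.

\begin{question}\label{q:main}
For which functions $f$ is there a $c>0$ such that $\Phi_f$ can be $(\Delta,\eps)$-estimated in $O(n^{1-c})$ bits for all $\Delta$ and $\eps$? What is the best $c$?
\end{question}

\subsubsection{Main Result}

We answer both parts of Question~\ref{q:main}.

\begin{theorem}[Eigenvalues, informal version of Theorem~\ref{thm:eig}]\label{thm:eig-informal}
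Let $f:\R\to\R$ be arbitrary.
\begin{enumerate}
\item Suppose $\Phi_f=\Phi_p$ on all graphs, where $p$ is a polynomial of degree $k\ge2$. Then $O(n^{1-1/\lfloor k/2\rfloor}\log n)$ bits suffice for all $\Delta,\eps$, and $\Omega(n^{1-1/\lfloor k/2\rfloor})$ bits are necessary for some $\Delta,\eps$.
\item Suppose $\Phi_f$ does not agree on all graphs with $\Phi_p$ for any polynomial $p$. Then for every $c>0$ there are $\Delta,\eps$ for which $\Omega(n^{1-c})$ bits are necessary.
\end{enumerate}
\end{theorem}

Polynomials of degree at most one give a multiple of $n$, which needs no estimation. So the spectral sums that can be estimated in polylogarithmic space are exactly the linear combinations of the numbers of vertices, edges and triangles. All others need $\Omega(\sqrt n)$ bits.

The criterion is easy to apply, because $p$ can always be chosen to agree with $f$ on the integers. Almost linear space is therefore necessary whenever $f|_{\Z}$ is not a polynomial. It is also necessary for every bounded $f$, unless $\Phi_f$ is a multiple of $n$.

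For arbitrary $f$ one cannot conclude that $f$ itself is a polynomial. If $f(\sqrt2)=1$, $f(-\sqrt2)=-1$ and $f=0$ elsewhere, then $\Phi_f$ vanishes on every graph, since $\sqrt2$ and $-\sqrt2$ always have the same multiplicity. The stronger conclusion does hold if $f$ is continuous and rational entries are allowed (Corollary~\ref{cor:cont}).

\subsection{Functions of Singular Values}\label{sec:sv}

Li and Woodruff~\cite{lw16} began the study of general sums $\sum_i f(\sigma_i)$ over the singular values of a streamed matrix. They considered matrices with $O(1)$ nonzero entries per row and column. For $f(x)=x^p$ with $p$ an even integer, they showed that the space complexity is $n^{1-2/p}$ up to logarithmic factors. For every other $p>0$ they proved a lower bound of $n^{1-g(\eps)}$, where $g(\eps)\to0$ as $\eps\to0$. Bury and Schwiegelshohn~\cite{bs15} had proved such a bound for the rank.

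By rescaling their hard instances, Li and Woodruff extended the lower bound to functions that behave like a suitable power near $0$ or near $\infty$. These are sufficient conditions for hardness. To our knowledge no necessary and sufficient condition was known, even for sparse matrices.

\subsubsection{Main Result}

\begin{theorem}[Singular values, informal version of Theorem~\ref{thm:sv}]
Let $f:[0,\infty)\to\R$ be arbitrary, and consider square zero-one matrices with $O(1)$ ones per row and column. If $\sum_i f(\sigma_i)$ always equals $\sum_i p(\sigma_i)$ for an even polynomial $p$ of degree $k\ge2$, then the optimal space exponent is $1-2/k$. If it is not given by any even polynomial, then the exponent is $1$.
\end{theorem}

So the even Schatten powers and their linear combinations are the only tractable sums. The hard instances have entries $0$ and $1$, and no rescaling is used. The lower bounds also hold for $(1+\eps)$-approximation, which is the guarantee studied in~\cite{lw16}.

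\subsection{Additive Graph Parameters}\label{sec:add}

A graph parameter $\psi$ is \emph{additive} if $\psi(G\sqcup G')=\psi(G)+\psi(G')$. Every such parameter has an expansion
\[
\psi(G)=\sum_{H\text{ connected}}\widehat\psi(H)\,\sub(H,G),
\]
where $\sub(H,G)$ is the number of subgraphs of $G$ isomorphic to $H$ (Lemma~\ref{lem:expand}). Let $\nu(H)$ be the size of a largest matching in $H$.

\subsubsection{Main Result}

\begin{theorem}[Additive parameters, informal version of Theorem~\ref{thm:add}]\label{thm:add-informal}
Fix $\Delta$, and let $\nu\ge1$ be the supremum of $\nu(H)$ over connected graphs $H$ of maximum degree at most $\Delta$ with $\widehat\psi(H)\ne0$. As $\eps\to0$, the optimal space exponent for $(\Delta,\eps)$-estimating $\psi$ is $1-1/\nu$, with $1/\infty=0$.
\end{theorem}

This theorem contains all the streaming arguments in the paper. It reduces the two spectral classifications to a question in algebra.

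All our results concern one pass, sparse inputs and constant accuracy. For a general $f$, we do not give explicit values of $\Delta$ and $\eps$ in the lower bounds.

\section{Technique Overview}\label{sec:overview}

\subsection{Key Lemma}

\begin{definition}[Switch family]\label{def:switch}
A \emph{$t$-switch family} is a family $(A_z)_{z\in\{0,1\}^t}$ of symmetric matrices on a common index set, together with pairwise disjoint index sets $V_1,\dots,V_t$, such that:
\begin{enumerate}
\item each entry in $V_i\times V_i$ depends only on $z_i$, and
\item every other entry is independent of $z$.
\end{enumerate}
The \emph{mixed difference} of a function $\psi$ on this family is $\sum_{z}(-1)^{|z|}\psi(A_z)$, where $|z|=z_1+\dots+z_t$.
\end{definition}

The simplest example starts from a graph with a matching $e_1,\dots,e_t$ and deletes $e_i$ when $z_i=0$.

\begin{lemma}[Key lemma, informal version of Lemma~\ref{lem:key}]\label{lem:key-informal}
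Let $f:\R\to\R$ be arbitrary and let $t\ge2$. Suppose the mixed difference of $\Phi_f$ vanishes on every $t$-switch family of graphs. Then $\Phi_f=\Phi_p$ on all graphs, for some polynomial $p$ of degree at most $2t-1$.
\end{lemma}

\paragraph{Warm-up: two switches.}
Take the path with three edges and switch its two end edges. The nonzero eigenvalues are
\[
\pm\tfrac{\sqrt5+1}{2},\ \pm\tfrac{\sqrt5-1}{2}\quad\text{(both present)},\qquad
\pm\sqrt2\quad\text{(one present)},\qquad
\pm1\quad\text{(neither present)}.
\]
For $f(x)=|x|$ the mixed difference is $2\sqrt5-4\sqrt2+2\ne0$, which gives an $\Omega(\sqrt n)$ lower bound. For $f(x)=x^4$ it is $14-2\cdot8+2=0$, but switching two opposite edges of a $4$-cycle gives $32-2\cdot14+4\ne0$.

Such computations get harder as $t$ grows, and they depend on $f$. Lemma~\ref{lem:key-informal} says that a suitable family exists whenever polynomials do not rule it out.

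\paragraph{Proof idea: isolating one root of unity.}
Lifts of graphs let us pass from zero-one matrices to integer matrices with zero diagonal. Next, $t$ switches can splice two long cycles into one. This shows that $\Phi_f$, evaluated on a long block circulant matrix, is proportional to its length. Diagonalizing the circulant gives a linear relation among the values $\Phi_f(M(\zeta))$, where $M$ is a matrix Laurent polynomial and $\zeta$ ranges over roots of unity.

To see how such a relation can be used, pretend that it is
\[
\Phi_f(M(1))+\Phi_f(M(-1))=\Phi_f(M(\mathrm{i}))+\Phi_f(M(-\mathrm{i})).
\]
Substitute $M(\zeta)=X+x_1(2+\zeta+\zeta^{-1})Y_1+x_2(\zeta+\zeta^{-1})Y_2$ and take the alternating sum over $x\in\{0,1\}^2$. The term with $\zeta=-1$ does not depend on $x_1$, and the terms with $\zeta=\pm\mathrm{i}$ do not depend on $x_2$. They cancel, leaving
\[
\Phi_f(X+4Y_1+2Y_2)-\Phi_f(X+4Y_1)-\Phi_f(X+2Y_2)+\Phi_f(X)=0 .
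\]
This is a finite difference in which $Y_1$ and $Y_2$ need not have disjoint supports.

Two obstacles arise in the actual proof. First, the relation holds only if the degree of $M$ is much smaller than the length of the cycle, yet we need an integer polynomial vanishing at each nontrivial root of unity. We use cyclotomic polynomials and choose a length with many prime factors, so that all their degrees are small.

Second, the steps of the resulting differences are multiples of a fixed integer, so they cannot detect a function such as parity. We run the argument for two coprime lengths and combine the results. It follows that $\Phi_f$ is a polynomial in the matrix entries, and orthogonal invariance identifies it as a trace.

\paragraph{Related work.}
Our lower bound reduces from the Boolean Hidden Hypermatching problem of Verbin and Yu~\cite{vy11}, which builds on~\cite{gkkrw07}. The reduction follows Li and Woodruff~\cite{lw16}. They showed that a gap between the even and odd cases of one family of gadgets gives a lower bound for any block-additive function. They then established that gap for powers by analyzing hypergeometric series. We allow all gadgets, prove a matching upper bound, and use Lemma~\ref{lem:key-informal} in place of the analysis of individual functions.

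Our algorithm is a form of the neighborhood sampling used for triangles in~\cite{pttw13}. Kallaugher, Kapralov and Price~\cite{kkp18} studied the counting of a single subgraph in bounded-degree graphs, and determined its complexity for linear sketches.

For Schatten norms, other stream orders and multiple passes are treated in~\cite{bcklwy18,bkks20,aksy20,an21}. Yang~\cite{y26} recently proved nearly quadratic bounds for sketching non-even Schatten norms of dense matrices. In the matrix--vector query model, Derezi\'nski, Epperly and Meyer~\cite{dem26} derive lower bounds for spectral sums from polynomial inapproximability.

Cancelling the terms of a functional equation one at a time by finite differences is a classical method; see Sz\'ekelyhidi~\cite{s82}. Alman, Chu, Miller, Narayanan, Sellke and Song~\cite{acmnss20} use an alternating sum over the corners of a box to isolate a finite difference from an eigenvalue formula. They do so to show that analytic entrywise maps preserving low rank are polynomials. Lemma~\ref{lem:isolate} uses this cancellation. The identity for the spectrum of a $2$-lift is standard~\cite{bl06}.

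\subsection{Additive Parameters}

Suppose a mixed difference over a matching of size $t$ is nonzero. Alice inserts many disjoint switched edges, and Bob inserts the remaining edges of many copies of the gadget. The value of $\psi$ then reveals the parity of the $t$ bits in each copy. This requires $\Omega(n^{1-1/t})$ bits.

If all these differences vanish, then only subgraphs with matching number less than $t$ occur in the expansion of $\psi$. In a copy of such a subgraph, the edges that arrive before all their neighbors form a matching. The algorithm catches the whole copy whenever it samples these at most $t-1$ edges, so a sampling rate of about $n^{-1/(t-1)}$ suffices.

\subsection{Eigenvalues and Singular Values}

By Theorem~\ref{thm:add-informal}, an $o(n^{1-1/t})$-space algorithm for $\Phi_f$ forces all $t$-fold mixed differences to vanish. Lemma~\ref{lem:key-informal} then produces the polynomial. Conversely, a closed walk of length at most $2t-1$ cannot contain $t$ disjoint edges. For singular values we pass to the bipartite graph of the matrix, whose eigenvalues are $\pm\sigma_i$.

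\newpage
\appendix
\section*{Appendix}

\paragraph{Roadmap.}
Section~\ref{app:prelim} fixes notation and collects the background we need. Section~\ref{app:add} classifies additive parameters. Section~\ref{app:spec} derives the two spectral classifications from the key lemma. Section~\ref{app:key} proves the key lemma and does not depend on Sections~\ref{app:add} and~\ref{app:spec}.

\section{Preliminaries}\label{app:prelim}

Section~\ref{app:notation} gives notation, Section~\ref{app:bhh} states the communication lower bound, and Section~\ref{app:expand} expands additive parameters into subgraph counts.

\subsection{Notation}\label{app:notation}

Graphs are finite and simple, and we identify a graph with its adjacency matrix. Subgraphs need not be induced. We write $K_m$ for the complete graph and $C_m$ for the cycle on $m$ vertices. Two edges are \emph{adjacent} if they share a vertex. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on the parameter being estimated and on $t,\Delta,\eps$.

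A matrix is \emph{hollow} if it is symmetric, has integer entries, and has zero diagonal. For a function $\Phi$ of matrices, let $\nabla_Y\Phi(X):=\Phi(X+Y)-\Phi(X)$. Euler's totient function is denoted by $\varphi$.

\subsection{Boolean Hidden Hypermatching}\label{app:bhh}

Let $t\ge2$ and let $N$ be a multiple of $2t$. In the problem $\mathrm{BHH}_{t,N}$, Alice holds $x\in\{0,1\}^N$. Bob holds a partition of $[N]$ into sets of size $t$, and a bit $w_J$ for each set $J$ of the partition. They are promised that there is a bit $b$ with
\[
w_J\oplus\bigoplus_{j\in J}x_j=b\qquad\text{for every }J.
\]
Alice sends one message, after which Bob must output $b$.

\begin{theorem}[Verbin and Yu~\cite{vy11}]\label{thm:bhh}
For fixed $t\ge2$, every randomized one-way protocol for $\mathrm{BHH}_{t,N}$ with error probability at most $1/3$ communicates $\Omega(N^{1-1/t})$ bits.
\end{theorem}

\subsection{Expansion into Subgraph Counts}\label{app:expand}

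For an additive parameter $\psi$ and a connected graph $H$, define
\begin{equation}\label{eq:coef}
\widehat\psi(H):=\sum_{F\subseteq E(H)}(-1)^{|E(H)\setminus F|}\,\psi\big((V(H),F)\big).
\end{equation}
In particular $\widehat\psi(K_1)=\psi(K_1)$.

\begin{lemma}[Expansion]\label{lem:expand}
For every graph $G$, we have $\psi(G)=\sum_H\widehat\psi(H)\sub(H,G)$, where $H$ ranges over isomorphism classes of connected graphs.
\end{lemma}

\begin{proof}
Let $G=(V,E)$. By M\"obius inversion, $\psi(G)=\sum_{F\subseteq E}m(F)$, where
\[
m(F)=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\psi\big((V,F')\big).
\]
We have $m(\emptyset)=|V|\,\psi(K_1)$. If $F\neq\emptyset$, the vertices not covered by $F$ add the same constant to every term, and this constant cancels. So $m(F)=\widehat\psi(H)$ when $F$ is the edge set of a connected graph $H$.

Otherwise $F$ is a union of two nonempty vertex-disjoint sets $F_1$ and $F_2$. Then $\psi((V,F'))$ is a function of $F'\cap F_1$ plus a function of $F'\cap F_2$. The alternating sum of each is zero, so $m(F)=0$.
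\end{proof}

\begin{lemma}[Closed walks]\label{lem:walks}
Let $p(x)=\sum_{j\le k}p_jx^j$.
\begin{enumerate}
\item If $H$ is connected and $\widehat{\Phi_p}(H)\ne0$, then $\nu(H)\le\lfloor k/2\rfloor$.
\item If $k\ge3$, then $\widehat{\Phi_p}(C_k)=2k\,p_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $H$ has at least one edge. The trace of $G^j$ counts closed walks of length $j$ in $G$. By inclusion--exclusion, the coefficient~\eqref{eq:coef} of this count is the number of closed walks of length $j$ in $H$ that use every edge of $H$. Such a walk visits at most $j$ vertices, which proves the first claim. In $C_k$ there are no such walks for $j<k$, and there are $2k$ for $j=k$.
\end{proof}

The next fact is not used in the proofs. It describes the scope of Theorem~\ref{thm:eig}.

\begin{fact}\label{fact:all}
If an additive parameter $\psi$ depends only on the spectrum of a graph, then $\psi=\Phi_f$ for some $f:\R\to\R$.
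\end{fact}

\begin{proof}
View a spectrum as an element of the free abelian group with basis $\R$. Graph spectra form a subsemigroup on which $\psi$ is additive, so $\psi$ extends to a homomorphism on the subgroup they generate. Since $\R$ is divisible, it extends further to the whole group. Let $f(x)$ be its value on the basis element $x$.
\end{proof}

\section{The Space Complexity of Additive Parameters}\label{app:add}

We prove the lower bound in Section~\ref{app:lower} and the upper bound in Section~\ref{app:upper}. Section~\ref{app:addmain} combines them.

\subsection{A Nonzero Mixed Difference Gives a Lower Bound}\label{app:lower}

\begin{lemma}\label{lem:lower}
Let $\psi$ be additive and let $t\ge2$. Let $H$ be a graph of maximum degree at most $\Delta$ with a matching $e_1,\dots,e_t$. For $z\in\{0,1\}^t$, let $H_z$ be $H$ with the edge $e_i$ deleted whenever $z_i=0$. Suppose that
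\[
\mu:=\sum_z(-1)^{|z|}\psi(H_z)\ne0 .
\]
Then $(\Delta,\eps)$-estimating $\psi$ requires $\Omega(n^{1-1/t})$ bits, where $\eps=|\mu|/(2^{t+1}|V(H)|)$.
\end{lemma}

\begin{proof}
We reduce from $\mathrm{BHH}_{t,N}$. For each $j\in[N]$, $a\in\{0,1\}$ and $u\in[2^{t-2}]$, reserve a pair of vertices, called the slot $(j,a,u)$. Different slots are disjoint. Alice puts an edge in the slot $(j,a,u)$ exactly when $x_j\oplus a=1$.

Consider one of Bob's sets $J=\{j_1<\dots<j_t\}$. For each $y\in\{0,1\}^t$ with $|y|\equiv w_J\pmod2$, Bob builds a copy of $H$ without the edges $e_1,\dots,e_t$. As the endpoints of $e_i$ he uses a slot of the form $(j_i,y_i,u)$, and he uses fresh vertices elsewhere. For each $i$ and $a$, exactly $2^{t-2}$ of these vectors $y$ have $y_i=a$. He can therefore use every slot exactly once.

Together with Alice's edges, the copy indexed by $y$ is $H_z$ with $z_i=x_{j_i}\oplus y_i$. As $y$ varies, $z$ runs once through all vectors with $|z|\equiv b\pmod 2$. So the final graph consists of $N/t$ disjoint copies of
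\[
\bigsqcup_{z:\ |z|\equiv b \bmod 2}H_z .
\]
It has $(N/t)2^{t-1}|V(H)|$ vertices and maximum degree at most $\Delta$. Its two possible values of $\psi$ differ by $(N/t)|\mu|$.

Given a large $n$, take the largest $N$ for which this graph has at most $n$ vertices, and add $O(1)$ isolated vertices to reach $n$. Then $N=\Theta(n)$ and $2\eps n<(N/t)|\mu|$. Alice runs the streaming algorithm on her edges and sends its memory to Bob, who continues with his edges. The estimate determines $b$ with probability at least $2/3$, so Theorem~\ref{thm:bhh} applies.
\end{proof}

The graphs in this proof satisfy $|\psi(G)|=O(n)$. The same lower bound therefore holds for approximation within a factor $1\pm\eps'$, for a small enough constant $\eps'$.

\subsection{Counting Subgraphs with Small Matching Number}\label{app:upper}

\begin{lemma}\label{lem:upper}
Let $s\ge1$ and let $H$ be a connected graph with $\nu(H)\le s$. For all $\Delta$ and all $\eps,\delta>0$, one pass and $O(n^{1-1/s}\log n)$ bits suffice to estimate $\sub(H,G)$ within $\eps n$, with probability at least $1-\delta$, on graphs of maximum degree at most $\Delta$.
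\end{lemma}

\begin{proof}
The case $H=K_1$ is trivial, so let $h=|E(H)|\ge1$. Put $\rho=\min\{1,Kn^{-1/s}\}$ for a large constant $K$.

\textbf{The algorithm.}
Each arriving edge is marked independently with probability $\rho$. A marked edge is stored with depth $0$. An unmarked edge is stored if it is adjacent to a stored edge of depth less than $h-1$. Its depth is then one more than the least depth of an adjacent stored edge. Stored edges are kept in order of arrival.

Let $H'$ be a copy of $H$ in $G$. Call an edge of $H'$ \emph{initial} if it arrives before every edge of $H'$ adjacent to it. The initial edges form a matching, so their number $\iota(H')$ is at most $s$. The output is
\[
Z=\sum_{H'}\rho^{-\iota(H')}\cdot\mathbf 1[\text{all initial edges of $H'$ are marked}].
\]

Suppose all initial edges of $H'$ are marked. Every other edge of $H'$ is adjacent to an earlier edge of $H'$. By induction, the $j$-th edge of $H'$ to arrive is stored with depth at most $j-1$. Hence all of $H'$ is stored, and $Z$ can be computed from the memory.

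\textbf{Accuracy.}
Each term of $Z$ has mean $1$ and second moment at most $\rho^{-s}$. Terms of edge-disjoint copies are independent. There are $O(n)$ copies, and each shares an edge with $O(1)$ others. Thus $\mathbb E Z=\sub(H,G)$ and $\operatorname{Var}Z\le C n\rho^{-s}$, where $C$ depends only on $H$ and $\Delta$. If $\rho=1$ the output is exact. Otherwise the variance is at most $Cn^2/K^s$. For large $K$, Chebyshev's inequality bounds the probability of an error above $\eps n$ by $\delta/2$.

\textbf{Space.}
Every stored edge lies within distance $h$ of a marked edge. So the expected number of stored edges is $O(\rho n)=O(n^{1-1/s})$. We abort if the number exceeds $2/\delta$ times this bound, which happens with probability at most $\delta/2$. Each stored edge takes $O(\log n)$ bits.
\end{proof}

\subsection{Main Result}\label{app:addmain}

\begin{theorem}[Formal version of Theorem~\ref{thm:add-informal}]\label{thm:add}
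Let $\psi$ be additive, and fix $\Delta\ge1$ and $t\ge2$.
\begin{enumerate}
\item Suppose $\widehat\psi(H)=0$ for every connected $H$ with maximum degree at most $\Delta$ and $\nu(H)\ge t$. Then for every $\eps>0$, the parameter $\psi$ can be $(\Delta,\eps)$-estimated in $O(n^{1-1/(t-1)}\log n)$ bits.
\item Otherwise there is an $\eps>0$ such that $(\Delta,\eps)$-estimating $\psi$ requires $\Omega(n^{1-1/t})$ bits.
\end{enumerate}
\end{theorem}

\begin{proof}
A graph with maximum degree at most $\Delta$ and matching number less than $t$ has at most $2\Delta(t-1)$ edges. So in the first case, Lemma~\ref{lem:expand} writes $\psi$, on graphs of maximum degree at most $\Delta$, as a finite linear combination of counts $\sub(H,\cdot)$ with $\nu(H)\le t-1$. Apply Lemma~\ref{lem:upper} to each count.

In the second case, take $H$ with $\widehat\psi(H)\ne0$ and a matching $M$ of size $t$ in $H$. Group the terms of~\eqref{eq:coef} according to $F\setminus M$. This writes $\widehat\psi(H)$ as a signed sum of mixed differences over $M$, one for each graph $(V(H),F'\cup M)$ with $F'\subseteq E(H)\setminus M$. At least one of them is nonzero, and Lemma~\ref{lem:lower} applies.
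\end{proof}

\section{Classifying Spectral Sums}\label{app:spec}

Section~\ref{app:link} connects Theorem~\ref{thm:add} to switch families. Sections~\ref{app:eig} and~\ref{app:sv} treat eigenvalues and singular values.

\subsection{From Coefficients to Switch Families}\label{app:link}

\begin{lemma}\label{lem:link}
Let $\psi$ be additive, and suppose $\widehat\psi(H)=0$ for every connected $H$ with $\nu(H)\ge t$. Then the mixed difference of $\psi$ vanishes on every $t$-switch family of graphs.
\end{lemma}

\begin{proof}
Let $(G_z)$ be such a family, with vertex set $V$ and index sets $V_1,\dots,V_t$. By Lemma~\ref{lem:expand},
\[
\psi(G_z)=\sum_{H'}\widehat\psi(H')\cdot\mathbf 1[H'\subseteq G_z],
\]
where $H'$ ranges over connected subgraphs of the complete graph on $V$. If $\widehat\psi(H')\ne0$ then $\nu(H')<t$, so some $V_i$ contains no edge of $H'$. The indicator then does not depend on $z_i$, and its alternating sum is zero.
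\end{proof}

\subsection{Main Result for Eigenvalues}\label{app:eig}

\begin{theorem}[Formal version of Theorem~\ref{thm:eig-informal}]\label{thm:eig}
Let $f:\R\to\R$ be any function and let $t\ge2$. The following are equivalent.
\begin{enumerate}
\item For all $\Delta$ and $\eps>0$, the parameter $\Phi_f$ can be $(\Delta,\eps)$-estimated in $o(n^{1-1/t})$ bits.
\item There is a polynomial $p$ of degree at most $2t-1$ with $\Phi_f(G)=\Phi_p(G)$ for every graph $G$.
\item For all $\Delta$ and $\eps>0$, the parameter $\Phi_f$ can be $(\Delta,\eps)$-estimated in $O(n^{1-1/(t-1)}\log n)$ bits.
\end{enumerate}
If they hold, then $p$ can be chosen with $p(j)=f(j)$ for all $j\in\Z$. If they fail, then $\Omega(n^{1-1/t})$ bits are necessary for some $\Delta$ and $\eps>0$.
\end{theorem}

\begin{proof}
The parameter $\Phi_f$ is additive. Consider the condition
\[
(\ast)\qquad \widehat{\Phi_f}(H)=0\quad\text{for every connected $H$ with }\nu(H)\ge t .
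\]
By Theorem~\ref{thm:add}, condition $(\ast)$ implies (3), and (3) clearly implies (1). By the same theorem, the failure of $(\ast)$ gives an $\Omega(n^{1-1/t})$ lower bound for some $\Delta$ and $\eps$. So (1), (3) and $(\ast)$ are equivalent.

Condition (2) implies $(\ast)$ by Lemma~\ref{lem:walks}. Conversely, $(\ast)$ implies (2), with $p=f$ on $\Z$, by Lemmas~\ref{lem:link} and~\ref{lem:key}.
\end{proof}

To deduce the first part of Theorem~\ref{thm:eig-informal}, take $t=\lfloor k/2\rfloor+1$ for the upper bound. For $k\ge4$, the lower bound follows from Theorem~\ref{thm:add} with $t=\lfloor k/2\rfloor$, because $\widehat{\Phi_p}(C_k)\ne0$. For $k\le3$ the lower bound is trivial. The second part follows by taking $t>1/c$.

\begin{corollary}[Continuous functions]\label{cor:cont}
Let $f$ be continuous and let $t\ge2$. Suppose that for every positive integer $m$ and all $\Delta,\eps$, the parameter $G\mapsto\Phi_f(G/m)$ can be $(\Delta,\eps)$-estimated in $o(n^{1-1/t})$ bits. Then $f$ is a polynomial of degree at most $2t-1$.
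\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:eig} to $x\mapsto f(x/m)$. It shows that $f$ agrees on $\frac1m\Z$ with a polynomial of degree at most $2t-1$. These polynomials all agree on $\Z$, so they are equal. Thus $f$ agrees with one polynomial on $\mathbb Q$, and by continuity on $\R$.
\end{proof}

\subsection{Main Result for Singular Values}\label{app:sv}

For $f:[0,\infty)\to\R$ and an $n\times n$ zero-one matrix $A$, let $S_f(A):=\sum_{i=1}^nf(\sigma_i(A))$. The stream lists the positions of the ones in $A$. In Definition~\ref{def:estimate}, $\Delta$ now bounds the number of ones in each row and column.

\begin{theorem}\label{thm:sv}
Let $f:[0,\infty)\to\R$ be any function and let $t\ge2$.
\begin{enumerate}
\item Suppose there is an even polynomial $p$ of degree at most $2t-2$ with $S_f=S_p$ on all square zero-one matrices. Then for all $\Delta$ and $\eps>0$, the sum $S_f$ can be $(\Delta,\eps)$-estimated in $O(n^{1-1/(t-1)}\log n)$ bits.
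\item Otherwise $\Omega(n^{1-1/t})$ bits are necessary for some $\Delta$ and $\eps>0$, even on symmetric matrices.
\end{enumerate}
In the first case, $p$ can be chosen to agree with $f$ on the nonnegative integers.
\end{theorem}

\begin{proof}
Put $g(x)=f(|x|)$. For a graph $G$ we have $S_f(G)=\Phi_g(G)$. For a square zero-one matrix $A$, the matrix
\[
B_A=\begin{bmatrix}0&A\\A^\top&0\end{bmatrix}
\]
is a graph with eigenvalues $\pm\sigma_i(A)$, so $S_f(A)=\frac12\Phi_g(B_A)$. A stream for either problem can thus be turned into a stream for the other, one item at a time.

If $g$ fails the conditions of Theorem~\ref{thm:eig}, the lower bound follows from $S_f(G)=\Phi_g(G)$. In that case no $p$ as in the first part exists, since it would give $\Phi_g=\Phi_p$ on all graphs.

If $g$ satisfies the conditions, the upper bound follows from $S_f(A)=\frac12\Phi_g(B_A)$. Moreover $\Phi_g=\Phi_p$ on graphs, where $\deg p\le2t-1$ and $p=g$ on $\Z$. Since $g$ is even, so is $p$, and hence $\deg p\le 2t-2$. Finally $S_f(A)=\frac12\Phi_p(B_A)=S_p(A)$.
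\end{proof}

\section{Spectral Sums with Vanishing Mixed Differences}\label{app:key}

The proof of the key lemma has five steps.
\begin{itemize}
\item Section~\ref{app:lift} extends the hypothesis from graphs to hollow matrices.
\item Section~\ref{app:cycle} turns it into a relation over roots of unity.
\item Section~\ref{app:isolate} extracts finite differences from that relation.
\item Section~\ref{app:trace} shows that a spectral sum which is polynomial in the entries is a trace.
\item Section~\ref{app:keymain} bounds the degree and concludes.
\end{itemize}
Throughout, we fix $f:\R\to\R$ and $t\ge2$, and write $\Phi=\Phi_f$. In Sections~\ref{app:lift}--\ref{app:isolate} we assume:
\begin{equation}\label{eq:hyp}
\text{the mixed difference of $\Phi$ vanishes on every $t$-switch family of graphs.}
\end{equation}

\subsection{From Graphs to Integer Matrices}\label{app:lift}

\begin{lemma}\label{lem:lift}
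Under~\eqref{eq:hyp}, the mixed difference of $\Phi$ vanishes on every $t$-switch family of hollow matrices.
\end{lemma}

\begin{proof}
For symmetric $B$ and $S$, the matrix $\left[\begin{smallmatrix}B&S\\S&B\end{smallmatrix}\right]$ is orthogonally similar to the direct sum of $B+S$ and $B-S$. Therefore
\begin{equation}\label{eq:lift}
\Phi(B+S)=\Phi\left(\begin{bmatrix}B&S\\S&B\end{bmatrix}\right)-\Phi(B-S).
\end{equation}
Let $(A_z)$ be a $t$-switch family of hollow matrices. Suppose $A_z=B_z+S_z$, where $B_z$ and $S_z$ are obtained from $A_z$ by applying fixed entrywise maps $\Z\to\Z$ that send $0$ to $0$. Then $(B_z-S_z)$ is a $t$-switch family of hollow matrices. So is the family of block matrices in~\eqref{eq:lift}, with index sets $V_i\times\{1,2\}$. The same holds for the block matrices with $S_z$ replaced by $-S_z$, and these have the same spectra.

We use induction on the largest absolute value $m$ of an entry in the family. If $m\le1$, let $B_z$ keep the entries equal to $1$ and let $S_z$ keep the entries equal to $-1$. Then $B_z-S_z$ and $\left[\begin{smallmatrix}B_z&-S_z\\-S_z&B_z\end{smallmatrix}\right]$ are graphs. The claim follows from~\eqref{eq:lift} and~\eqref{eq:hyp}.

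If $m\ge2$, let $S_z$ contain the sign of each entry of $A_z$ with absolute value at least $2$, and zeros elsewhere. Put $B_z=A_z-S_z$. All entries of $B_z$, $S_z$ and $B_z-S_z$ have absolute value at most $m-1$. The claim follows from~\eqref{eq:lift} and the induction hypothesis.
\end{proof}

\subsection{Splicing Cycles}\label{app:cycle}

Let $D$ be a hollow matrix and let $E$ be any integer matrix of the same size. For a permutation $\pi$ without fixed points, let $P_\pi$ be the matrix with ones in the positions $(u,\pi(u))$. Define the hollow matrix
\[
Z(\pi):=I\otimes D+P_\pi\otimes E+P_\pi^\top\otimes E^\top .
\]
Let $\tau(a):=\Phi(Z(\pi))$ when $\pi$ is a single cycle of length $a$. For general $\pi$, the matrix $Z(\pi)$ is block diagonal with one block per cycle. So $\Phi(Z(\pi))$ is the sum of $\tau$ over the cycle lengths of $\pi$.

\begin{lemma}[Splicing]\label{lem:splice}
Under~\eqref{eq:hyp}, we have $\tau(a+b)=\tau(a)+\tau(b)$ for all $a,b\ge2t$.
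\end{lemma}

\begin{proof}
Start with the two cycles $(u_0\,u_1\cdots u_{a-1})$ and $(v_0\,v_1\cdots v_{b-1})$. For $z\in\{0,1\}^t$, obtain $\pi_z$ by redirecting
\[
u_{2i-2}\mapsto v_{2i-1},\qquad v_{2i-2}\mapsto u_{2i-1}
\]
for each $i$ with $z_i=1$. The $i$-th change affects only blocks whose row and column are both indexed by $\{u_{2i-2},u_{2i-1},v_{2i-2},v_{2i-1}\}$. These sets are disjoint, so $(Z(\pi_z))$ is a $t$-switch family.

Suppose $|z|$ is even. After $2t-1$ steps, $\pi_z$ takes $u_0$ to $u_{2t-1}$ and $v_0$ to $v_{2t-1}$. So it has two cycles, of lengths $a$ and $b$. If $|z|$ is odd, the two endpoints are exchanged, and $\pi_z$ is one cycle of length $a+b$. The mixed difference is therefore $2^{t-1}(\tau(a)+\tau(b)-\tau(a+b))$, and it vanishes by Lemma~\ref{lem:lift}.
\end{proof}

\begin{lemma}[A relation over roots of unity]\label{lem:roots}
Assume~\eqref{eq:hyp}. Let $r\ge1$ and $k\ge2t$ be integers. Let $M(\zeta)=\sum_{j=-r}^rM_j\zeta^j$, where the matrices $M_j=M_{-j}$ are hollow. Then
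\[
\sum_{\zeta^{k^2r}=1}\Phi(M(\zeta))=k\sum_{\zeta^{kr}=1}\Phi(M(\zeta)).
\]
\end{lemma}

\begin{proof}
Note that $M(\zeta)$ is real symmetric when $|\zeta|=1$. For $a\ge2t$, let $P$ be the cyclic shift on $ar$ points and put $W=\sum_jP^j\otimes M_j$. Diagonalizing $P$ shows that
\[
\Phi(W)=\sum_{\zeta^{ar}=1}\Phi(M(\zeta)).
\]

Split the $ar$ points into $a$ groups of $r$ consecutive points. Set $M_j=0$ for $|j|>r$, and define block matrices $D$ and $E$ by
\[
D_{\alpha,\beta}=M_{\beta-\alpha},\qquad E_{\alpha,\beta}=M_{r+\beta-\alpha}\qquad(0\le\alpha,\beta<r).
\]
Then $D$ is hollow, and neither $D$ nor $E$ depends on $a$. The matrix $W$ connects each group only to itself, through $D$, and to its two cyclic neighbors, through $E$ and $E^\top$. So $W=Z(\pi)$ for a cycle $\pi$ of length $a$, and $\Phi(W)=\tau(a)$. Repeated use of Lemma~\ref{lem:splice} gives $\tau(k^2)=k\,\tau(k)$, which is the claim.
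\end{proof}

\subsection{Isolating One Root of Unity}\label{app:isolate}

\begin{lemma}[Isolation]\label{lem:isolate}
Assume~\eqref{eq:hyp}. Let $k\ge2t$ and $r$ be positive integers with $\varphi(r)\le r/k^2$. Put $Q=k^2r$, and let $\mathcal D$ be the set of divisors $d>1$ of $Q$. Then for all hollow matrices $X$ and $(Y_d)_{d\in\mathcal D}$ of the same size,
\[
\Big(\prod_{d\in\mathcal D}\nabla_{Q^2Y_d}\Big)\Phi(X)=0 .
\]
\end{lemma}

\begin{proof}
For $d\in\mathcal D$, let $c_d\in\Z[\zeta]$ be the $d$-th cyclotomic polynomial. Its degree is
\[
\varphi(d)\le\varphi(k^2r)\le k^2\varphi(r)\le r .
\]
It divides $1+\zeta+\dots+\zeta^{d-1}$ in $\Z[\zeta]$, so the integer $c_d(1)$ divides $d$. Hence
\[
g_d(\zeta):=\frac{Q^2}{c_d(1)^2}\,c_d(\zeta)\,c_d(\zeta^{-1})
\]
is a Laurent polynomial with integer coefficients and exponents in $[-r,r]$. It is invariant under $\zeta\mapsto\zeta^{-1}$, vanishes at the roots of unity of order $d$, and satisfies $g_d(1)=Q^2$.

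For $x\in\{0,1\}^{\mathcal D}$, apply Lemma~\ref{lem:roots} to
\[
M_x(\zeta):=X+\sum_{d\in\mathcal D}x_d\,g_d(\zeta)\,Y_d .
\]
Multiply the resulting identity by $(-1)^{|x|}$ and sum over $x$. Every root $\zeta\ne1$ on either side has some order $d\in\mathcal D$. For this root, $M_x(\zeta)$ does not depend on $x_d$, so its terms cancel in pairs. Only $\zeta=1$ remains, with coefficient $1$ on the left and $k$ on the right. Since $k\ne1$,
\[
\sum_{x}(-1)^{|x|}\,\Phi\Big(X+Q^2\sum_{d\in\mathcal D}x_dY_d\Big)=0 .
\]
Up to sign, this is the stated iterated difference.
\end{proof}

\begin{lemma}[Polynomial in the entries]\label{lem:poly}
Under~\eqref{eq:hyp}, for every $n$ the restriction of $\Phi$ to hollow $n\times n$ matrices is a polynomial function of the entries.
\end{lemma}

\begin{proof}
Let $k=2t$ and $k'=2t+1$. The product of $1-1/\ell$ over all primes $\ell$ outside any finite set is zero. So there is a product $r$ of distinct primes not dividing $k'$ with $\varphi(r)/r\le k^{-2}$. Likewise there is a product $r'$ of distinct primes not dividing $kr$ with $\varphi(r')/r'\le k'^{-2}$. The integers $Q=k^2r$ and $Q'=k'^2r'$ are coprime.

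By Lemma~\ref{lem:isolate}, there are $m$ and $m'$ such that $\Phi$ is annihilated by every product of $m$ operators of the form $\nabla_{Q^2Y}$, and by every product of $m'$ operators of the form $\nabla_{Q'^2Y}$. Here $Y$ is hollow and may vary from factor to factor.

Choose integers $\alpha,\beta$ with $\alpha Q^2+\beta Q'^2=1$. Every hollow $Y$ equals $U+U'$, where $U=Q^2\alpha Y$ and $U'=Q'^2\beta Y$. Then
\[
\nabla_Y=\nabla_U+\nabla_{U'}+\nabla_U\nabla_{U'} .
\]
Expand a product of $m+m'$ arbitrary operators $\nabla_Y$ by this identity. Each term has at least $m$ factors of the first kind or at least $m'$ of the second. All the operators commute, so the product annihilates $\Phi$.

The hollow $n\times n$ matrices form the lattice $\Z^{\binom n2}$. By Newton's interpolation formula, a function on this lattice whose differences of order $m+m'$ all vanish is a polynomial.
\end{proof}

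\subsection{Identifying the Polynomial}\label{app:trace}

\begin{lemma}\label{lem:trace}
Suppose that for every $n$, the restriction of $\Phi$ to hollow $n\times n$ matrices is a polynomial function of the entries. Then there is a polynomial $p$ such that $\Phi=\Phi_p$ on all hollow matrices and $p=f$ on $\Z$.
\end{lemma}

\begin{proof}
\textbf{Allowing a diagonal.}
Let $M$ be any symmetric integer matrix. The matrices $M\otimes K_2$ and $M\otimes K_3$ are hollow and depend linearly on $M$. The spectra of $K_2$ and $K_3$ are $\{1,-1\}$ and $\{2,-1,-1\}$. Therefore
\[
\Theta(M):=\Phi(M\otimes K_3)-2\Phi(M\otimes K_2)=\Phi(2M)-2\Phi(M)
\]
is a polynomial function of the entries of $M$, for each size of $M$. We have $\Theta=\Phi_\theta$ for $\theta(x)=f(2x)-2f(x)$. The case of $1\times1$ matrices shows that $\theta$ agrees on $\Z$ with a polynomial $q(x)=\sum_jq_jx^j$.

\textbf{Orthogonal invariance.}
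Fix $n$. Let $R$ be the polynomial on real symmetric $n\times n$ matrices that equals $\Theta-\Phi_q$ on integer matrices. Let $O$ be a rational orthogonal matrix, with common denominator $h$. If $\Lambda$ is diagonal with entries in $h^2\Z$, then $O\Lambda O^\top$ has integer entries and integer eigenvalues. So $R(O\Lambda O^\top)=0$. This expression is a polynomial in $\Lambda$, so it vanishes for all real diagonal $\Lambda$.

Every orthogonal matrix is a product of reflections, and every reflection is a limit of reflections along rational vectors. Rational orthogonal matrices are thus dense in the orthogonal group. By continuity and the spectral theorem, $R=0$. Hence
\begin{equation}\label{eq:double}
\Phi(2M)-2\Phi(M)=\sum_jq_j\tr M^j
\end{equation}
for every symmetric integer matrix $M$.

\textbf{Recovering $\Phi$.}
On hollow $n\times n$ matrices, write $\Phi=\sum_j\Phi^{(j)}$ with $\Phi^{(j)}$ homogeneous of degree $j$. Comparing degrees in~\eqref{eq:double} gives $(2^j-2)\Phi^{(j)}(A)=q_j\tr A^j$. This determines $\Phi^{(j)}$ for $j\ne1$.

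The function $\Phi$ is invariant under conjugation by diagonal matrices with entries $\pm1$, and so is its linear part $\Phi^{(1)}$. These conjugates of a hollow matrix average to zero, so $\Phi^{(1)}=0$. Thus $\Phi=\Phi_{p_0}$ on all hollow matrices, where
\[
p_0(x)=\sum_{j\ne1}\frac{q_j}{2^j-2}\,x^j .
\]

\textbf{Matching $f$ on the integers.}
Let $e=f-p_0$, so that $\Phi_e$ vanishes on hollow matrices. Evaluating it on $K_{j+1}$ and $-K_{j+1}$ gives, for all $j\ge0$,
\[
e(j)+j\,e(-1)=0,\qquad e(-j)+j\,e(1)=0 .
\]
The case $j=1$ gives $e(-1)=-e(1)$, and so $e(j)=j\,e(1)$ for all $j\in\Z$. Take $p(x)=p_0(x)+e(1)\,x$. Hollow matrices have trace zero, so $\Phi_p=\Phi_{p_0}$ on them.
\end{proof}

\subsection{Main Result}\label{app:keymain}

\begin{lemma}[Key lemma, formal version of Lemma~\ref{lem:key-informal}]\label{lem:key}
Let $f:\R\to\R$ be any function and let $t\ge2$. Suppose the mixed difference of $\Phi_f$ vanishes on every $t$-switch family of graphs. Then there is a polynomial $p$ of degree at most $2t-1$ such that $p=f$ on $\Z$ and $\Phi_f(A)=\Phi_p(A)$ for every hollow matrix $A$. In particular, $\Phi_f=\Phi_p$ on all graphs.
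\end{lemma}

\begin{proof}
Lemmas~\ref{lem:poly} and~\ref{lem:trace} provide $p$, so only the degree bound remains. Suppose $k=\deg p\ge2t$. The cycle $C_k$ has a matching $M$ of size $t$. Grouping the terms of~\eqref{eq:coef} according to $F\setminus M$ writes $\widehat{\Phi_f}(C_k)$ as a signed sum of mixed differences over $M$, all of which are zero. But Lemma~\ref{lem:walks} gives $\widehat{\Phi_f}(C_k)=\widehat{\Phi_p}(C_k)=2k\,p_k\ne0$. This contradiction shows that $\deg p\le2t-1$.
\end{proof}

\end{document}
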